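# Trapped surfaces from total energy alone: the Einstein–Maxwell equations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sufficiently short pulse of gravitational or electromagnetic radiation with a given positive total energy forms a trapped surface, in every spacetime dimension $n+2\ge4$. We assume no symmetry, no pointwise lower bound on the flux, and no bound on derivatives along the generators. A pulse of width $\delta$ may oscillate with full amplitude at the critical angular scale $\delta^{1/2}$. The result is uniform in the radius of the initial cone. An elliptic equation gives the sharp location of the trapped surface.

## 1. Introduction

### 1.1 Known results

Christodoulou [Ch] proved that short pulses form trapped surfaces in vacuum. Klainerman and Rodnianski [KR] allowed angular derivatives to cost a factor $\delta^{-1/2}$. Yu [Y] extended their theorem to the Einstein–Maxwell system. Besides upper bounds on the data, including derivatives along the generators, his Main Theorem has two hypotheses:

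* **(a)** the incoming flux exceeds a threshold in *every* direction;
* **(b)** the scaled angular derivatives of the data satisfy an additional *smallness* condition.

The strongest later result for this system is due to An and Athanasiou [AA]. It is scale-critical, that is, uniform in the initial radius. It has been extended to Yang–Mills fields [AMY] and charged scalar fields [SW]. These theorems keep (a) and the derivatives along the generators. They also bound unscaled angular derivatives, which is stronger than (b).

In vacuum, Klainerman, Luk and Rodnianski [KLR] replaced (a) by a local lower bound, for Christodoulou's data. An and Luk [AL] proved the first scale-critical theorem. Anisotropic horizons were constructed by An and Han [AH] in vacuum, and by An [An] for a scalar field. Carruth's recent proof in vacuum [Ca] keeps versions of (a) and (b). Shiromizu, Izumi and Yoshida [SIY] derive a pointwise flux criterion for general matter, assuming existence and the required estimates. Other vacuum mechanisms appear in [CK2, Li]. All these works are in $3+1$ dimensions.

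### 1.2 The data

Let $n\ge2$. Let $(S,\mathring\gamma)$ be the unit $n$-sphere, and write $\langle\cdot\rangle$ for the mean over $S$. We solve
$$\mathrm{Ric}_{\mu\nu}=F_{\mu\lambda}F_\nu{}^\lambda-\tfrac1{2n}g_{\mu\nu}F_{\kappa\lambda}F^{\kappa\lambda},\qquad dF=0,\qquad \operatorname{div}F=0$$
in double null form,
$$g=-2a\,du\,d\hat v+\gamma(d\theta-b\,du,\ d\theta-b\,du).$$
For $\hat v\le0$ the solution is Minkowski space: $F=0$, $a=1$, $b=0$ and $\gamma=r^2\mathring\gamma$, where $r=-u+\hat v/2$.

Fix $\delta>0$, $r_0\ge1$ and $T\ge1$. On the outgoing cone $H=\{u=-r_0,\ 0\le\hat v\le T\delta\}$ set $a=1$. The free data are the trace-free part $\hat\chi$ of $\chi=\frac12\partial_{\hat v}\gamma$ and the one-form $\alpha=F(\partial_{\hat v},\cdot)$. Identify $(TS,\gamma)$ isometrically with $(TS,\mathring\gamma)$ by parallel transport along the generators, and prescribe
$$(\hat\chi,\alpha)=\delta^{-1/2}r_0^{-n/2}\,\Psi(\hat v/\delta,\theta).$$
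Here $\Psi(v,\theta)$ is smooth for $v\le T$ and vanishes unless $0\le v\le1$. It may depend on $\delta$. Define
$$m(\theta)=\int_0^1|\Psi|^2dv,\qquad \beta^2=\Big\langle\int_0^1|\delta^{1/2}\mathring\nabla\Psi|^2dv\Big\rangle,$$
$$\|\Psi\|_\delta^2=\sup_{\theta_0\in S}\ \sum_{k\le n+6}\delta^{-n/2}\int_0^1\!\int_{B(\theta_0,\delta^{1/2})}|(\delta^{1/2}\mathring\nabla)^k\Psi|^2 .$$
Sobolev's inequality and a covering argument give
$$\max m+\beta^2\le C_n\|\Psi\|_\delta^2. \tag{1.1}$$

For a positive function $R$ on $S$, put $\Sigma_R=\{\hat v=T\delta,\ u=-R(\theta)\}$ and
$$Q[R]=R^{n-1}\Big(\frac n2-\mathring\Delta\log R-\frac{n-2}2|\mathring\nabla\log R|^2\Big).$$
If $m\not\equiv0$, the equation $Q[R]=m$ has a unique positive solution $R_m$ (Lemma 6).

### 1.3 Results

**Theorem 1.** Let $n\ge2$ and $A,E,\nu>0$. There are $c_0>0$ and $r_*\in(0,1)$, and for each $T\ge1$ there are $\delta_0>0$ and $r_1\ge1$, with the following property. Suppose that $\delta\le\delta_0$, $r_0\ge1$ and
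$$\|\Psi\|_\delta\le A,\qquad \langle m\rangle\ge E,\qquad \beta^2\le c_0T .$$
Then a smooth solution exists on $-r_0\le u\le-r_*$, $0\le\hat v\le T\delta$. In this region:

1. There is a trapped sphere $\Sigma_R$ with $\|R-\lambda R_m\|_{C^1}\le\nu$, where $\lambda=\min(1,r_0/\max R_m)$.
2. If $r_0\ge r_1$, then $\lambda=1$, and every spacelike $\Sigma_R$ with nonpositive outgoing expansion satisfies $R\le R_m+\nu$.
3. If $\max m\le(1-\nu)\frac n2r_0^{n-1}$, then $\operatorname{tr}\chi>0$ on $H$, so no section of $H$ is trapped.

By (1.1), the condition on $\beta$ holds automatically once $T\ge C_nA^2/c_0$. This gives:

**Corollary 2.** Given $n,A,E$, there are $T$ and $\delta_0$ such that all data with $\delta\le\delta_0$, $r_0\ge1$, $\|\Psi\|_\delta\le A$ and $\langle m\rangle\ge E$ form a trapped surface.

The improvements over the results above are as follows.

* **Hypothesis (b) is removed.** For example, $\Psi=\cos(\delta^{-1/2}k(\theta))\Psi_0(v,\theta)$ is allowed. Such pulses diffract, and we find the trapped surface $T$ pulse widths behind the front. To our knowledge this is new even in $3+1$ vacuum. If $\beta$ is small, as in [Ch, AA], one can take $T=1$.
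* **Hypothesis (a) is removed for Einstein–Maxwell.** For example, the purely electromagnetic pulse $\Psi=(0,f(v)\vartheta(\theta))$ works with $T=1$ for any nonzero $f$ and one-form $\vartheta$. On $S^2$ such a pulse always violates (a), because $\vartheta$ has a zero.
* **All dimensions are covered.** We know of no earlier short pulse theorem without symmetry for $n\ge3$, even in vacuum.
* **The theorem is scale-critical and needs only $L^2$ bounds along the generators.** The constants do not depend on $r_0$.
* **The location is sharp,** by part 2. If $m\ge\frac n2\varrho^{n-1}$ for a constant $\varrho>0$, then $R_m\ge\varrho$. For $n=2$ this is Yu's threshold, to leading order.

There are limitations. For $n=2$ we use eight angular derivatives, which is fewer than [AA, SW] but more than [KR, Y]. The number $\delta_0$ comes from a compactness argument. We do not recover the vacuum regime of [AL] in which $A^2/E$ grows as $\delta\to0$.

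### 1.4 Methods and cited results

We use the parabolic scaling of [KR]. Carruth [Ca] observed that it turns a short pulse into small data whose shear obeys a linear wave equation to leading order. The renormalized curvature comes from Luk and Rodnianski [LR], and the mass aspect functions from [CK1]. The deformation of spheres along an incoming cone is due to [KLR]. We add a dimension-independent system of estimates, a bound on the energy lost by diffraction, and a homogenization argument.

Besides standard elliptic theory, we use the following results.

* Local existence and uniqueness for the spacelike Cauchy problem.
* Rendall's theorem: smooth characteristic data on two transversally intersecting null hypersurfaces have a unique smooth development to the future of, and near, the intersection. See [Re], and [CP, §§1–2] for arbitrary dimension and Maxwell sources.
* The Gagliardo–Nirenberg inequalities for tensors on a closed manifold, whose constants do not depend on the metric [Ha, §12].

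## 2. The equations

Replace $(g,F)$ by $(\delta^{-1}g,\delta^{-1/2}F)$ and put $v=\hat v/\delta$. The field equations and the form of the metric are unchanged. We use these variables from now on. The background is
$$\gamma=r^2\gamma_0,\qquad \gamma_0=\delta^{-1}\mathring\gamma,\qquad r=-u+\delta v/2,\qquad 0\le v\le T.$$
In orthonormal frames the data are $\delta^{1/2}r_0^{-n/2}\Psi$.

Let $L=\partial_v$ and $\bar L=\partial_u+b$, so that $g(L,\bar L)=-a$. A bar denotes the conjugate quantity, obtained by exchanging $L$ and $\bar L$. With $\mathbf D$ the spacetime connection and $X$ tangent to the spheres,
$$\mathbf D_XL=\chi(X)+\bar\eta(X)L,\qquad \mathbf D_{\bar L}L=a\eta,\qquad \eta+\bar\eta=d\log a,\qquad \partial_vb=a(\bar\eta-\eta).$$
Put $\omega=L\log a$, $\alpha=F(L,\cdot)$, $\rho=a^{-1}F(L,\bar L)$ and $\sigma=F|_{TS}$.

The operators $\nabla,d,\operatorname{div}$ are those of $(S,\gamma)$, with $(\operatorname{div}\sigma)_B=\nabla^A\sigma_{AB}$. The Riemann, Ricci and scalar curvatures of $\gamma$ are $\mathcal R,\mathrm{Rc},\mathrm{Sc}$. The projections of $\mathbf D_L,\mathbf D_{\bar L}$ to the spheres are $\nabla_4,\nabla_3$.

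The Raychaudhuri, Codazzi and Gauss equations give
$$L(a^{-1}\operatorname{tr}\chi)=-a^{-1}(|\chi|^2+|\alpha|^2),\tag{2.1}$$
$$\nabla_4\eta+\chi\cdot\eta=\operatorname{div}\chi-d\operatorname{tr}\chi+\operatorname{tr}\chi\,\bar\eta-\mathrm{Ric}(L,\cdot),$$
$$\nabla_3\chi+\tfrac12\operatorname{tr}\bar\chi\,\chi+\tfrac12\operatorname{tr}\chi\,\bar\chi=a\big(\operatorname{sym}\nabla\eta+\eta\otimes\eta-\tfrac12\mathrm{Rc}+\tfrac12\mathrm{Ric}|_{TS}\big),\tag{2.2}$$
$$L\bar\omega=a\big(2\eta\cdot\bar\eta-|\eta|^2+\tfrac12\mathrm{Sc}-\tfrac12\operatorname{tr}\mathrm{Ric}|_{TS}\big)-\mathrm{Ric}(L,\bar L)+\operatorname{tr}\chi\operatorname{tr}\bar\chi-\chi\cdot\bar\chi .$$
Maxwell's equations are
$$L\rho+\operatorname{tr}\chi\,\rho=\operatorname{div}\alpha,\qquad \partial_v\sigma=d\alpha,$$
$$\nabla_3\alpha+\tfrac12\operatorname{tr}\bar\chi\,\alpha=\tfrac a2(\operatorname{div}\sigma+d\rho)+\chi\cdot\bar\alpha-\tfrac12\operatorname{tr}\chi\,\bar\alpha+(\eta,\bar\eta)*(\rho,\sigma).$$
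The conjugate equations also hold, with $\bar\rho=-\rho$. The symbol $*$ denotes a sum of contractions whose coefficients are constants times integer powers of $a$.

Subtract the background:
$$\chi'=\chi-\frac{\delta}{2r}\gamma,\qquad\bar\chi'=\bar\chi+\frac1r\gamma,\qquad \mathcal R'_{ABCD}=\mathcal R_{ABCD}-\frac\delta{r^2}(\gamma_{AC}\gamma_{BD}-\gamma_{AD}\gamma_{BC}).$$
Let $\mathrm{Rc}',\mathrm{Sc}'$ be the traces of $\mathcal R'$. Group the unknowns as
$$P=(\chi',\alpha),\qquad M=(\eta,\bar\eta,\rho,\sigma),\qquad G=\big(M,\bar\chi',\bar\alpha,(a-1)/r\big).$$
Put $B_{ABC}=(\operatorname{curl}\chi')_{ABC}=\nabla_A\chi'_{BC}-\nabla_B\chi'_{AC}$.

Terms written with the letters $P,M,G$ are schematic, as are terms carrying a factor $\delta$. All other coefficients are exact. Let $\mathcal Q=\delta G/r+P*G+G*G$. We have $\mathrm{Ric}(L,\cdot)=\alpha*M$, while $\mathrm{Ric}|_{TS}$ and $\mathrm{Ric}(L,\bar L)$ have the form $\alpha*\bar\alpha+M*M$. Therefore
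$$\begin{aligned}
\nabla_3\chi'-\tfrac n{2r}\chi'&=a(\operatorname{sym}\nabla\eta-\tfrac12\mathrm{Rc}')+\tfrac1{2r}\operatorname{tr}\chi'\,\gamma+\mathcal Q,\\
\nabla_3\alpha-\tfrac n{2r}\alpha&=\tfrac a2(\operatorname{div}\sigma+d\rho)+\mathcal Q,
\end{aligned}\tag{2.3}$$
$$\begin{aligned}
\nabla_4\bar\chi'&=a(\operatorname{sym}\nabla\bar\eta-\tfrac12\mathrm{Rc}')+P/r+\mathcal Q,\\
\nabla_4\bar\alpha&=\tfrac a2(\operatorname{div}\sigma-d\rho)+P/r+\mathcal Q,
\end{aligned}\tag{2.4}$$
$$\begin{aligned}
\nabla_4(\eta,\rho,\sigma)&=(\operatorname{div}\chi'-d\operatorname{tr}\chi',\ \operatorname{div}\alpha,\ d\alpha)+\delta M/r+P*M,\\
\nabla_4\mathcal R'_{ABCD}&=\nabla_DB_{ABC}-\nabla_CB_{ABD}+\delta\mathcal R'/r+\delta P/r^2+P*\mathcal R',
\end{aligned}\tag{2.5}$$
$$\begin{aligned}
\nabla_3\bar\eta-\tfrac1r\bar\eta&=\operatorname{div}\bar\chi'-d\operatorname{tr}\bar\chi'-\tfrac nr\eta+G*G,\\
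\nabla_3(-\rho,\sigma)&=(\operatorname{div}\bar\alpha,\ d\bar\alpha)+M/r+G*G,\\
\nabla_3\mathcal R'_{ABCD}-\tfrac2r\mathcal R'_{ABCD}&=\nabla_D\bar B_{ABC}-\nabla_C\bar B_{ABD}+\delta G/r^2+G*\mathcal R',
\end{aligned}\tag{2.6}$$
$$L\bar\omega=\tfrac a2\mathrm{Sc}'-\tfrac{n-1}r\operatorname{tr}\chi'+\mathcal Q.\tag{2.7}$$
The curvature equations are the formula for the variation of $\mathcal R$ under the metric variations $2\chi$ and $2\bar\chi$.

Finally, put
$$\tau=a^{-1}\operatorname{tr}\chi-\frac{n\delta}{2r},\qquad z=ra^{-1}\operatorname{tr}\bar\chi+n=a^{-1}\big(r\operatorname{tr}\bar\chi'+n(a-1)\big).$$
Then (2.1) and its conjugate become exactly
$$aL\tau=\frac{n\delta^2(a-1)}{4r^2}-\frac\delta r\operatorname{tr}\chi'-|P|^2,\tag{2.8}$$
$$\bar Lz-\frac zr=-\frac{n(1-a^{-1})}r-\frac ra\big(|\bar\chi'|^2+|\bar\alpha|^2\big).\tag{2.9}$$
All the perturbation quantities vanish on $v=0$.

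## 3. Existence

Put $N=n+4$, $\ell=N-3$ and $\mathfrak d=r\nabla$. For a unit ball $\mathcal B$ of $(S,\gamma_0)$, define
$$|\phi|_k^2=\sum_{j\le k}\int_{\mathcal B}|\mathfrak d^j\phi|^2\,d\mathrm{vol}_\gamma .$$
Let $\mathfrak e=\exp(-K(v+1/|u|))$, where $K$ is a large constant chosen below. We take the following mixed norms of $\mathfrak e|\phi|_k$, and then the supremum over $\mathcal B$:

| $X_k$ | $X_k^*$ | $Y_k$ | $Z_k$ | $W_k$ |
|---|---|---|---|---|
| $L^\infty_uL^2_v$ | $L^2_vL^\infty_u$ | $L^\infty_vL^2_u$ | $L^2_uL^2_v$ | $L^\infty_uL^\infty_v$ |

Set $\mathcal N=\mathcal N_1+\mathcal N_0$, where
$$\mathcal N_1=\|P\|_{X_N}+\|G\|_{Y_N}+\|r\mathcal R'\|_{Y_{N-1}},$$
$$\mathcal N_0=\|P\|_{X^*_\ell}+\|M\|_{W_{N-1}}+\|(G,r^2\mathcal R')\|_{W_{N-2}}+\|rG\|_{W_\ell}.$$

**Theorem 3.** Given $n,T$ and $r_*\in(0,1)$, there are $K,C,\varepsilon_0$ with the following property. If $r_0\ge1$, $\delta\le\varepsilon_0$ and $\varepsilon:=\delta^{1/2}\|\Psi\|_\delta\le\varepsilon_0$, then a smooth solution exists on $[-r_0,-r_*]\times[0,T]\times S$, and $\mathcal N\le C\varepsilon$.

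We argue by continuity on the regions $\{u+v\le t\}$. The bootstrap assumptions are $\frac12\le a\le2$, $\frac12\gamma_0\le r^{-2}\gamma\le2\gamma_0$, and that $\mathcal N$ is small in terms of $K$.

In this section, constants in $\lesssim$ depend only on $n,T,r_*$. Constants that also depend on $K$ are written $C_K$. The letter $\mathcal E$ denotes any quantity bounded by $C_K(\varepsilon+\delta\mathcal N+\mathcal N^2)$. We shall prove $\mathcal N\le\mathcal E$. We often use
$$\|\phi\|_{Z_k}\lesssim\|\phi\|_{Y_k},\qquad \|\phi/r\|_{Z_k}\lesssim\|\phi\|_{X_k}.$$

### 3.1 Tools

**Products.** Kato's inequality reduces the Sobolev inequalities for tensors on $\mathcal B$ to scalar ones, which need only the $C^0$ bound on $\gamma$. Thus $\sup_{\mathcal B}|\phi|\lesssim r^{-n/2}|\phi|_p$ for $p>n/2$, and
$$|\mathfrak d^i\phi\otimes\mathfrak d^j\psi|_0\lesssim r^{-n/2}|\phi|_p|\psi|_k\qquad(i+j\le k\le p,\ \ p>n/2).\tag{3.1}$$
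Since $\ell\ge N/2$ and $\ell>n/2$, for $i+j\le N$ the left side is also bounded by a constant times $r^{-n/2}(|\phi|_N|\psi|_\ell+|\phi|_\ell|\psi|_N)$.

From $\mathfrak da=ra(\eta+\bar\eta)$ and the $W_{N-1}$ bound on $M$, multiplication by $a^{\pm1}$ is bounded in $|\cdot|_k$ for $k\le N$. Likewise $\|(a-1)/r\|_{W_N}\le C_K\mathcal N$. Multiplication by $r^2\mathcal R$ is bounded for $k\le N-2$. As $n\ge2$, we obtain
$$\|r\,P*G\|_{Z_N}+\|r^2\,G*G\|_{Y_N}\le C_K\mathcal N^2.\tag{3.2}$$
For the first term, pair $P\in X_N$ with $rG\in W_\ell$, and $P\in X^*_\ell$ with $G\in Y_N$.

The same bounds hold at order $N-i-j$ when the factors carry $i$ and $j$ derivatives $\mathfrak d$. In this count, $r\mathcal R'$ obeys the same bounds as $\mathfrak dG$. We call all these terms *quadratic errors*.

**Commutators.** The variation formula for the connection, with $\bar Lr=-1$ and $Lr=\delta/2$, gives
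$$[\nabla_3,\mathfrak d]\phi=\bar\chi'*\mathfrak d\phi+\mathfrak d\bar\chi'*\phi,\qquad[\nabla_4,\mathfrak d]\phi=\chi'*\mathfrak d\phi+\mathfrak d\chi'*\phi.\tag{3.3}$$
Commuting $\mathfrak d^j$ with $a\nabla$ or $\nabla$ produces terms
$$\mathfrak d^{i-1}(aM)*\mathfrak d^{j-i+1}\phi,\qquad \mathfrak d^{i-1}(r\mathcal R')*\mathfrak d^{j-i}\phi,\qquad \delta r^{-1}\mathfrak d^{j-1}\phi\qquad(1\le i\le j).\tag{3.4}$$

**Transport in $v$.** By (3.1), (3.3) and Gronwall's inequality, a tensor vanishing on $v=0$ satisfies
$$|\phi|_k(u,v)\lesssim\int_0^v|\nabla_4\phi|_k\,dv'\qquad(k\le N).\tag{3.5}$$
Apply this to (2.8), and use $\operatorname{tr}\chi'=a\tau+n\delta(a-1)/2r$. The result is
$$\|r\tau\|_{W_N}+\|\operatorname{tr}\chi'\|_{W_N}+\|\operatorname{tr}\chi'\|_{Y_N}+\|r\operatorname{tr}\chi'\|_{W_\ell}\le C_K(\delta\mathcal N+\mathcal N^2).\tag{3.6}$$
Integrating (2.7) and the equations for $\partial_vb$ and $\partial_v(r^{-2}\gamma)$, and using $\mathcal N_0$, we get the pointwise bounds
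$$\sum_{j\le1}|\mathfrak d^j(G,\bar\omega,b)|\le C_K\mathcal Nr^{-2},\qquad|r^{-2}\gamma-\gamma_0|_{\gamma_0}\le C_K\mathcal N.\tag{3.7}$$
These improve the bootstrap assumptions on $a$ and $\gamma$.

**Localization.** Let $w=\exp(-\operatorname{dist}_{\gamma_0}(\cdot,\theta_0))$ and $|\phi|_w^2=\int_Sw|\phi|^2d\mathrm{vol}_\gamma$. Then $|\mathfrak dw|\lesssim w$. The norm $|\phi|_w$ controls $|\phi|_0$ on the ball centred at $\theta_0$. Conversely, $|\phi|_w$ is bounded by a sum of ball norms whose coefficients have a uniformly bounded sum. Hence estimates in $|\cdot|_w$ imply the corresponding estimates in all our mixed norms.

**Transport in $u$.** Suppose $\nabla_3\phi-\frac pr\phi=h$ with $p\le n/2$. Since $\operatorname{tr}\bar\chi=-n/r+O(r^{-2})$,
$$\partial_u|\phi|_w^2\le Cr^{-2}|\phi|_w^2+2\int w\,\phi\cdot h,\qquad |\phi|_w(u)\lesssim|\phi|_w(-r_0)+\int_{-r_0}^u|h|_w.\tag{3.8}$$
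The weight $\mathfrak e$ decreases in $u$ and $v$, so inserting it in (3.5) or in the second inequality of (3.8) costs nothing. Hardy's inequality then gives
$$\|\phi\|_{W_0}+\|\phi\|_{Y_0}\lesssim r_0^{1/2}\sup_H|\phi|_0+\|rh\|_{Y_0}.\tag{3.9}$$

**Energy.** Let $\mathcal D$ be a constant-coefficient contraction of $\nabla$, with formal adjoint $\mathcal D^*$. Suppose that $\psi=0$ on $v=0$ and
$$\nabla_3\phi-\tfrac pr\phi=a_1\mathcal D\psi+h_1,\qquad\nabla_4\psi=-a_2\mathcal D^*\phi+h_2,$$
where $p\le n/2$ and $a_1,a_2\in\{1,a\}$. Then, for large $K$,
$$\|\phi\|_{X_0}+\|\psi\|_{Y_0}\lesssim\sup_{\mathcal B}\big\||\phi|_0(-r_0,\cdot)\big\|_{L^2_v}+K^{-1/2}\big(\|rh_1\|_{Z_0}+\|h_2\|_{Z_0}\big).\tag{3.10}$$
To see this, put $I=\int w\,(a_2/a_1)|\phi|^2$ and $J=\int w|\psi|^2$. Integrating by parts and using (3.6) and (3.7),
$$\partial_uI+\partial_vJ\lesssim u^{-2}I+J+I^{1/2}|h_1|_w+J^{1/2}|h_2|_w.$$
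The factor $\mathfrak e^2$ contributes $-2K\mathfrak e^2(u^{-2}I+J)$. Hence
$$\partial_u(\mathfrak e^2I)+\partial_v(\mathfrak e^2J)\lesssim K^{-1}\mathfrak e^2\big(u^2|h_1|_w^2+|h_2|_w^2\big).$$
Integration over rectangles proves (3.10). The case $\mathcal D=0$ covers a single transport equation.

**Elliptic estimate.** For a one-form or symmetric two-tensor $\xi$, integration by parts and $|r^2\mathcal R|\lesssim1$ give
$$|\mathfrak d\xi|_w\lesssim|r\operatorname{curl}\xi|_w+|r\operatorname{div}\xi|_w+|\xi|_w.$$
The same identity applies to $\mathfrak d^j\xi$ for $j\le N-1$. The commutators contain at most $N-2$ derivatives of $r^2\mathcal R$. By induction, for $V=X$ or $Y$,
$$\|\xi\|_{V_N}\lesssim\|r\operatorname{curl}\xi\|_{V_{N-1}}+\|r\operatorname{div}\xi\|_{V_{N-1}}+\|\xi\|_{V_0}.\tag{3.11}$$
For symmetric $\xi$, the one-form $\operatorname{div}\xi-d\operatorname{tr}\xi$ is a trace of $\operatorname{curl}\xi$.

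### 3.2 The initial cone

On $H$ we have $a=1$ and $\bar\eta=-\eta$. The parallel frame $e$ satisfies $\partial_v(re)=-\chi'\cdot re$. Together with (2.8), this is an ordinary differential equation in the algebra $H^{N+2}(\mathcal B,\gamma_0)$, with forcing of size $\varepsilon r_0^{-n/2}$ in $L^2_v$.

It is therefore solvable on $[0,T]$, with $r^{-2}\gamma-\gamma_0=O(\varepsilon)$ in $H^{N+2}$, $\||P|_{N+2}\|_{L^2_v}\lesssim\varepsilon$ and $r_0|\operatorname{tr}\chi'|_{N+2}\lesssim\varepsilon$.

Next integrate (2.5), then (2.4), and finally the trace of the conjugate of (2.2), which reads
$$L\operatorname{tr}\bar\chi'=\operatorname{div}\bar\eta-\tfrac12\mathrm{Sc}'+\tfrac nr\operatorname{tr}\chi'-\operatorname{tr}\chi\operatorname{tr}\bar\chi'+\alpha*\bar\alpha+M*M.$$
Each is linear in its new unknowns, with coefficients integrable in $v$. We obtain
$$r_0|M|_{N+1}+r_0|(\bar\chi',\bar\alpha)|_N+r_0^2|(\mathcal R',\operatorname{tr}\bar\chi')|_N\lesssim\varepsilon\quad\text{on }H.$$
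Consequently every data term below is $O(\varepsilon)$.

### 3.3 The high norm

Put $\mathcal F=\mathcal E+K^{-1/2}\mathcal N_1$.

**Step 1: energy estimates.** Take the curl of the first equation in (2.3), and $d$ of the equation for $\eta$. Use the identities
$$(\operatorname{curl}\mathrm{Rc}')_{ABC}=-\nabla^D\mathcal R'_{ABCD},\qquad(\operatorname{curl}\operatorname{sym}\nabla\eta)_{ABC}=\tfrac12\nabla_C(d\eta)_{AB}+\mathcal R*\eta,$$
$$(d\operatorname{div}\chi')_{AB}=\nabla^CB_{ABC}+\mathcal R*\chi'.$$
The principal parts are
$$\nabla_3(rB)-\tfrac n{2r}\,rB\simeq a\,\mathcal D(r\mathcal R',r\,d\eta),\qquad\nabla_4(r\mathcal R',r\,d\eta)\simeq-\mathcal D^*(rB).$$
Here $\mathcal D(\mathcal R,\varpi)_{ABC}=\frac12(\nabla^D\mathcal R_{ABCD}+\nabla_C\varpi_{AB})$. The adjoint is taken for the norm $\frac14|\mathcal R|^2+\frac12|\varpi|^2$ on tensors antisymmetric in each index pair.

Maxwell's equations have the same form, with $\mathcal D(\rho,\sigma)=\frac12(d\rho+\operatorname{div}\sigma)$ and the norm $\frac12\rho^2+\frac14|\sigma|^2$. The conjugate systems have this form with $\mathcal D$ replaced by $-\mathcal D^*$. So (3.10) applies to four pairs:

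| $\phi$ | $\psi$ | $p$ | commute with $\mathfrak d^j$ for |
|---|---|---|---|
| $rB$ | $r(\mathcal R',d\eta)$ | $n/2$ | $j\le N-1$ |
| $r(\mathcal R',d\bar\eta)$ | $r\bar B$ | $0$ | $j\le N-1$ |
| $\alpha$ | $(\rho,\sigma)$ | $n/2$ | $j\le N$ |
| $(-\rho,\sigma)$ | $\bar\alpha$ | $0$ | $j\le N$ |

By (2.3)–(2.6), (3.3) and (3.4), each $h_1$ consists of quadratic errors and terms $r^{-1}\mathfrak d^{\le N}(G,\operatorname{tr}\chi')$. Each $h_2$ consists of quadratic errors and terms $r^{-1}\mathfrak d^{\le N}(P,G)$. As before, $r\mathcal R'$ counts as $\mathfrak dG$. By (3.2) and (3.6),
$$\|rh_1\|_{Z_0}+\|h_2\|_{Z_0}\lesssim\mathcal N_1+\mathcal E.$$

The same bound holds for the undifferentiated equations of $\chi',\eta,\bar\chi'$, with their whole right sides treated as sources. It also holds, up to order $N-1$, for $\nabla_4(r\mu)$, where
$$\mu=\operatorname{div}\eta-\tfrac12\mathrm{Sc}'.$$
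Indeed, the principal part of $L\,\mathrm{Sc}'$ is $2\operatorname{div}(\operatorname{div}\chi'-d\operatorname{tr}\chi')$, so the second derivatives cancel.

Now apply (3.10), and then (3.11) to $\chi'$ and $\eta$, using (3.6). This gives
$$\|P\|_{X_N}+\|(\eta,\rho,\sigma,\bar\alpha)\|_{Y_N}+\|(r\mathcal R',r\bar B)\|_{Y_{N-1}}+\|\bar\chi'\|_{Y_0}\lesssim\mathcal F.\tag{3.12}$$

In Steps 2–4 we commute $\mathfrak d$ with $\nabla_3$ on quantities of the form $G$, $\mathfrak dG$ or $rG$. By (3.2), the commutators $h$ satisfy $\|rh\|_{Y_0}\le\mathcal E$.

**Step 2: $\bar\eta$.** In the first equation of (2.6), the derivative term is a trace of $\bar B$. So (3.9) and (3.12) give
$$\|\bar\eta\|_{W_{N-1}}+\|\bar\eta\|_{Y_{N-1}}\lesssim\mathcal F.$$
By (2.6), the function $\bar\mu=\operatorname{div}\bar\eta-\frac12\mathrm{Sc}'$ satisfies
$$\nabla_3(r\bar\mu)-\tfrac1r(r\bar\mu)=-n\operatorname{div}\eta+\delta G/r+\text{quadratic errors of type }G*G.$$
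Since $1\le n/2$, (3.9) gives $\|r\bar\mu\|_{Y_{N-1}}\lesssim\mathcal F$. Also $d\bar\eta=-d\eta$. Hence (3.11) yields $\|\bar\eta\|_{Y_N}\lesssim\mathcal F$.

**Step 3: the lapse.** By (2.7), (3.5), (3.6) and (3.12), we have $\|r\bar\omega\|_{Y_{N-1}}\lesssim\mathcal F$. Apply (3.9) to $\bar L(a-1)=a\bar\omega$ to get
$$\|a-1\|_{W_{N-1}}+\|a-1\|_{Y_{N-1}}\lesssim\mathcal F.$$
Let $h=-n(1-a^{-1})/r$ be the linear source in (2.9). Since $\mathfrak d(a^{\pm1})/r=\pm a^{\pm1}(\eta+\bar\eta)$,
$$\|(a-1)/r\|_{Y_N}+\|rh\|_{Y_{N-1}}+\|h\|_{Y_{N+1}}\lesssim\mathcal F.$$

**Step 4: $\bar\chi'$.** Equations (2.9) and (3.9) give $\|z\|_{W_{N-1}}+\|z\|_{Y_{N-1}}\lesssim\mathcal F$. At order $N$, use the first inequality of (3.8) and integrate by parts once:
$$\Big|\int w\,\mathfrak d^Nz\cdot\mathfrak d^Nh\Big|\lesssim|\mathfrak d^{N-1}z|_w\big(|\mathfrak d^{N+1}h|_w+|\mathfrak d^Nh|_w\big).$$
After multiplication by $\mathfrak e^2$, the $u$-integral of the right side is $O(\mathcal F^2)$. Thus $\|z\|_{W_N}\lesssim\mathcal F$.

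It follows that $\operatorname{tr}\bar\chi'=az/r-n(a-1)/r$ is $O(\mathcal F)$ in $Y_N$. By (3.11) and (3.12), so is $\bar\chi'$.

We have shown $\mathcal N_1\lesssim\mathcal E+K^{-1/2}\mathcal N_1$, with a constant independent of $K$. Fix $K$ large. Then $\mathcal N_1\le\mathcal E$.

### 3.4 The low norm

Steps 2 and 3 already bound $\bar\eta$ and $a-1$ in $W_{N-1}$. The other bounds follow in this order.

1. The right sides of (2.3), multiplied by $r$, are at most $\mathcal E$ in $Z_\ell$. So (3.8) gives $\|P\|_{X_\ell^*}\le\mathcal E$.
2. Equations (2.5), (3.1) and (3.5) give $\|r(\eta,\rho,\sigma)\|_{W_{N-1}}+\|r^2\mathcal R'\|_{W_{N-2}}\le\mathcal E$.
3. Equations (2.4), (3.1) and (3.5) give $\|r(\bar\chi',\bar\alpha)\|_{W_{N-2}}\le\mathcal E$.
4. The source in the equation for $\bar\eta$ is now at most $\mathcal Er^{-2}$ in $|\cdot|_\ell$. So (3.8) gives $\|r\bar\eta\|_{W_\ell}\le\mathcal E$.

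Hence $\mathcal N\le C_K(\varepsilon+\delta\mathcal N+\mathcal N^2)$. For small $\varepsilon_0$ this gives $\mathcal N\le C\varepsilon$ and closes the bootstrap.

### 3.5 Continuation

Rendall's theorem starts the solution. Suppose it exists for $u+v<t$. We show that all its derivatives are bounded there. Constants may now depend on the particular smooth data.

The quantities $G,\nabla M,\mathcal R,a^{\pm1}$ are bounded. By (2.3) and Gronwall's inequality, so is $P$. For any $k$, let
$$e_k=\|(P,G)\|_{H^k(S)}+\|\mathcal R\|_{H^{k-1}(S)}.$$
Consider the four pairs and the equations for $\mu,\bar\mu,\tau,z$, with $k$ in place of $N$. By the Gagliardo–Nirenberg inequalities, all their sources are bounded in $L^2(S)$ by $C_k(1+e_k)$. By the elliptic estimate and $d\log a=\eta+\bar\eta$, the sum of their energy densities controls $e_k^2$ up to an additive constant. Add the energy inequalities with the weight $e^{-K_k(u+v)}$, for $K_k$ large. This gives $e_k\in L^2(du\,dv)$ for every $k$.

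Integrating the equations now gives $(P,\bar\eta)\in L^2_vL^\infty_uH^k$ and $(\bar\chi',\bar\alpha)\in L^2_uL^\infty_vH^k$ for every $k$. Gronwall's inequality then bounds, uniformly in every $H^k$, first $(\eta,\rho,\sigma,\mathcal R)$, then $\bar\eta$ and $a$, and then $\bar\chi,\bar\alpha,P,\omega,\bar\omega,b,\gamma$.

For null derivatives, use induction on their number. The only ones not given directly by the equations are $\nabla_4^j(P,\omega)$ and $\nabla_3^j(\bar\chi,\bar\alpha,\bar\omega,b)$. After commutation, these satisfy linear transport systems along $\bar L$ and $L$ respectively, whose coefficients and sources have already been bounded.

So the solution extends smoothly to the spacelike slice $u+v=t$. The usual last-slice argument (see [Lu]) extends it further. One solves the Cauchy problem from the slice, applies Rendall's theorem where the slice meets the initial cones, and extends the optical functions by the eikonal equation. This proves Theorem 3. $\square$

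## 4. The flux

From now on $\|\Psi\|_\delta\le A$ and $\delta$ is small, so $\mathcal N\lesssim\delta^{1/2}$. Constants may depend on $n,A,T,r_*$, but not on $\delta$ or $r_0$. Put
$$\Phi=\big(|u|^{n/2-2}\chi',\ |u|^{n/2-1}\alpha\big),\qquad\mathfrak m(R,\theta)=\delta^{-1}\int_0^T|\Phi(-R,v,\theta)|_{\gamma_0}^2\,dv.$$
Then $\mathfrak m(r_0,\cdot)=m+O(\delta^{1/2})$. By (2.8),
$$\operatorname{tr}\chi(-R,T,\theta)=\delta\Big(\frac n{2R}-\frac{\mathfrak m(R,\theta)}{R^n}\Big)+O(\delta^{3/2}/R).\tag{4.1}$$

**Lemma 4.** We have $\mathfrak m+|\partial_R\mathfrak m|+\delta^{1/2}|\mathring\nabla\mathfrak m|\lesssim1$. For $\zeta\in C^\infty(S)$ and constants $r_*\le R\le R'\le r_0$,
$$\langle\zeta^2\mathfrak m(R,\cdot)\rangle\le\langle\zeta^2\mathfrak m(R',\cdot)\rangle+C_\zeta\delta^{1/2}.\tag{4.2}$$
Moreover,
$$\langle\mathfrak m(r_*,\cdot)\rangle\ge\langle m\rangle-\beta\sqrt{\frac{2\langle m\rangle}{r_*T}}-C\delta^{1/2}.\tag{4.3}$$

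*Proof.* Call $h$ *negligible* if $\|r^2h\|_{X_n}\lesssim\delta$. Put
$$\Pi=\big(\operatorname{sym}\nabla\eta-\tfrac12\mathrm{Rc}',\ \tfrac12(\operatorname{div}\sigma+d\rho)\big).$$
By (3.1), (3.6) and the bound on $\mathcal N$, the terms $\mathcal Q$, $\operatorname{tr}\chi'/r$, $\nabla^2\operatorname{tr}\chi'$, $(a-1)\Pi$ and $\mathcal R*P$ are negligible. The principal part of $\nabla_4\mathrm{Rc}'$ is $2\operatorname{sym}\nabla\operatorname{div}\chi'-\nabla^2\operatorname{tr}\chi'-\Delta\chi'$. Hence, up to negligible terms, (2.3) and (2.5) give
$$\nabla_3P-\tfrac n{2r}P=\Pi,\qquad\nabla_4\Pi=\tfrac12\Delta P.$$

Let $\Gamma$ be the difference of the connections of $\gamma$ and $\gamma_0$. It vanishes at $v=0$, and $\partial_v\Gamma$ is linear in $\nabla\chi'$. So $\Gamma$ and its first angular derivative are $O(\delta^{1/2})$ with respect to $\gamma_0$. Using this and (3.7), we may replace $\gamma$ by $u^2\gamma_0$ and $b$ by $0$, with negligible pointwise errors. With $Vy(v)=\int_0^vy$ and $s=1/|u|-1/r_0$, we obtain
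$$\partial_s\Phi=\tfrac12\Delta_{\gamma_0}V\Phi+h,\qquad\sup_{s,\theta}\|h\|_{L^2_v}\lesssim\delta,\qquad0\le s\le1/r_*.\tag{4.4}$$
The first assertion follows from (4.4) and the $X_N$ bound on $P$.

Consider the homogeneous equation on an eigenspace of $-\Delta_{\gamma_0}$ with eigenvalue $\kappa\ge0$. It reads $\partial_sy=-\frac\kappa2Vy$. Therefore
$$\partial_s\|y\|_{L^2(0,T)}^2=-\tfrac\kappa2|Vy(s,T)|^2.\tag{4.5}$$
In particular, the homogeneous evolution is a contraction on $L^2([0,T]\times S)$. Since $|d\zeta|_{\gamma_0}=O(\delta^{1/2})$ and $\Delta_{\gamma_0}\zeta=O(\delta)$, the tensor $\zeta\Phi$ also satisfies an equation of the form (4.4). Duhamel's formula gives (4.2).

Summing the exponential series for $Ve^{-s\kappa V/2}$ gives, for data $y_0$ supported in $[0,1]$,
$$Vy(s,T)=\int_0^1J_0\big(\sqrt{2\kappa s(T-v)}\big)\,y_0(v)\,dv.$$
The Bessel function satisfies $J_0(x)^2\le1/x$, and $\int_0^1(T-v)^{-1/2}dv\le2T^{-1/2}$. Thus, for $\kappa>0$,
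$$|Vy(s,T)|^2\le2(2\kappa sT)^{-1/2}\|y_0\|^2.$$
By (4.5), the energy lost up to time $s$ is at most $(2\kappa s/T)^{1/2}\|y_0\|^2$.

Apply this to the data $\delta^{1/2}\Psi$, and sum over eigenspaces using Cauchy–Schwarz. By Duhamel's formula, $\Phi$ differs from this homogeneous solution by $O(\delta)$ in mean square. This proves (4.3). $\square$

## 5. The expansion of a graph

Let $U=-R(\theta)$ and $\xi=dU/(1-b\cdot dU)$. The tangent vectors of $\Sigma_R$ are $X+\xi(X)\bar L$. Its null normals are $\bar L$ and $L+a\xi+\frac a2|\xi|^2\bar L$. The incoming expansion is $\operatorname{tr}\bar\chi$, which is negative by (3.7). The frame relations of §2 give the outgoing expansion
$$\Theta[R]=\operatorname{tr}\chi+a\Big(\operatorname{div}\xi+2\eta\cdot\xi-\bar\chi(\xi,\xi)+\tfrac12\operatorname{tr}\bar\chi\,|\xi|^2\Big)+\xi\cdot\nabla_3(a\xi).\tag{5.1}$$
Where $|\mathring\nabla R|$ is bounded, this expression is elliptic in $U$ for small $\delta$. So if $R\le R'$ with equality at such a point, then $\Theta[R]\ge\Theta[R']$ there.

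**Lemma 5.** Suppose $r_*\le R\le r_0$, $\|R\|_{C^1}\lesssim1$ and $\|R\|_{C^2}\lesssim\delta^{-1/4}$, with norms taken in $\mathring\gamma$. Then $\Sigma_R$ is spacelike and
$$\Theta[R]=\delta R^{-n}\big(Q[R]-\mathfrak m(R(\theta),\theta)\big)+O(\delta^{5/4}).$$

*Proof.* With respect to $\gamma_0$, we have $dU=O(\delta^{1/2})$, and the Hessian of $U$ is $O(\delta^{3/4})$. In particular $b\cdot dU=O(\delta)$, so $\Sigma_R$ is transverse to $\bar L$ and hence spacelike.

We also have $\partial_ub=O(\delta^{1/2})$. To see this, differentiate $\partial_vb=a(\bar\eta-\eta)$ in $u$. Then use (2.6), (3.7), and the fact that the Lie derivative of $\eta+\bar\eta$ along $\bar L$ is $d\bar\omega$. It follows from (5.1) that
$$\Theta[R]=\operatorname{tr}\chi+\Delta_\gamma U+2\eta\cdot dU+\frac{2-n/2}{r}|dU|_\gamma^2+O(\delta^{5/4}).$$

The terms $2\eta\cdot dU$ and $\gamma^{AB}\Gamma_{AB}^C\partial_CU$ may each have size $\delta$, but they cancel to leading order. Indeed, $2\eta^C$ and $\gamma^{AB}\Gamma^C_{AB}$ both vanish at $v=0$. By (2.5) and (3.6), the $v$-derivative of each equals $2(\operatorname{div}\chi')^C+O(\delta)$ in $L^1_v$. Hence
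$$\Delta_\gamma U+2\eta\cdot dU=\delta R^{-2}\mathring\Delta U+O(\delta^{5/4}).$$
Now insert $U=-R$ and (4.1). $\square$

## 6. The trapped surface

Put $q=(n-2)/2$. To each positive $R$ associate $f=(R^q-1)/q$, or $f=\log R$ if $n=2$. Then
$$Q[R]=R^{n/2}\mathcal Af,\qquad\mathcal Af=\mathcal A_0f+\tfrac n2,\qquad\mathcal A_0=-\mathring\Delta+\tfrac{nq}2 .$$
The operator $\mathcal A_0$ is invertible on functions of mean zero. Fix $p>n$, put $A_1=C_nA^2$, and let
$$\mathcal M=\{m\in L^\infty(S):\ 0\le m\le A_1,\ \langle m\rangle\ge E/2\}.$$
This set is compact and metrizable in the weak-$*$ topology.

**Lemma 6.** For $m\in\mathcal M$, the equation $Q[R]=m$ has a unique positive solution $R_m\in W^{2,p}$. It has the following properties.

* There are $c_1\le1\le C_1$, depending only on $n,A,E$, with $0<c_1\le R_m\le C_1$.
* The map $m\mapsto R_m$ preserves order, and is continuous from the weak-$*$ topology to $C^1$.
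* If $0<\lambda<1$, every $C^1$ neighbourhood of $\lambda R_m$ contains an $R\in W^{2,p}$ with $Q[R]$ bounded and $Q[R]\le m-c$ for some $c>0$. If $\lambda>1$, the same holds with $Q[R]\ge m+c$.

*Proof.* For $n=2$, solve $\mathcal Af_0=m/\langle m\rangle$ with $\langle f_0\rangle=0$. For $n\ge3$, solve $\mathcal Af_0=m$. In that case $1+qf_0=q\mathcal A_0^{-1}m$ has a positive lower bound, because the Green function does.

In both cases the corresponding $R_0$ is bounded above and below, and $cm\le Q[R_0]\le Cm$, uniformly on $\mathcal M$. Since $Q[\lambda R]=\lambda^{n-1}Q[R]$, small and large multiples of $R_0$ are sub- and supersolutions of $\mathcal Af=mR^{-n/2}$. Monotone iteration gives a solution, with uniform positive bounds and a uniform $W^{2,p}$ bound.

If $m_1\le m_2$, test the difference of the two equations against $(f_1-f_2)_+$. Since $R^{-n/2}$ is strictly decreasing in $f$, this function is constant. Since $m_1\not\equiv0$, it is zero. This proves monotonicity and uniqueness. Continuity follows from uniqueness and the compactness of $W^{2,p}\subset C^1$.

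Finally, let $f_\lambda$ correspond to $\lambda R_m$, and solve $\mathcal A_0\phi=m-\langle m\rangle$. Then
$$\mathcal A(f_\lambda+t\phi)=\big(\lambda^{n-1}(\lambda R_m)^{-n/2}+t\big)m-t\langle m\rangle.$$
Take $t$ small and positive if $\lambda<1$, and small and negative if $\lambda>1$. $\square$

The next lemma shows that only the weak limit of the flux matters.

**Lemma 7.** Fix $T$, and take a sequence of solutions with $\delta_j\to0$ and $r_{0,j}\to r_0\in[1,\infty]$. Let $R\in W^{2,p}$ satisfy $r_*<R<r_0$ and $Q[R]\in L^\infty$. Suppose $\mathfrak m_j(R(\cdot),\cdot)\to h$ weak-$*$.

Then there are smooth $R_j\to R$ in $C^1$, with $\|R_j\|_{C^2}\lesssim\delta_j^{-1/4}$, such that uniformly on $S$
$$Q[R_j]-\mathfrak m_j(R_j(\cdot),\cdot)=d_j+o(1).$$
Here $d_j$ is a mollification of $Q[R]-h$ by a nonnegative kernel.

*Proof.* Mollify $R$ and $Q[R]-h$ at scale $\delta_j^{1/2}$, obtaining $\tilde R_j$ and $d_j$. Put
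$$H_j=\tilde R_j^{-n/2}\big(\mathfrak m_j(\tilde R_j,\cdot)+d_j\big).$$
By Lemma 4, $H_j$ is smooth and uniformly bounded, with Lipschitz constant $O(\delta_j^{-1/2})$. It tends weak-$*$ to $\mathcal Af$, where $f$ corresponds to $R$. In particular $c_j=\langle H_j-\mathcal Af\rangle\to0$.

Solve $\mathcal A_0\phi_j=H_j-\mathcal Af-c_j$ with $\langle\phi_j\rangle=0$. Then $\phi_j\to0$ weakly in $W^{2,p}$, and hence strongly in $C^1$. The function $f_j=f+\phi_j$ solves $\mathcal Af_j=H_j-c_j$, so it is smooth. Schauder's estimate gives
$$\|f_j\|_{C^2}\lesssim1+\|H_j\|_{C^{1/2}}\lesssim\delta_j^{-1/4}.$$
Let $R_j$ correspond to $f_j$. Then $Q[R_j]=R_j^{n/2}(H_j-c_j)$. The conclusion follows because $R_j-\tilde R_j\to0$ uniformly and $\partial_R\mathfrak m_j$ is bounded. $\square$

### Proof of Theorem 1

Put $r_*=c_1/(4C_1)$. By Lemma 6 and compactness, there is $\iota\in(0,E/2)$ such that, for $m,m'\in\mathcal M$,
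$$\langle|m-m'|\rangle\le\iota\quad\Longrightarrow\quad\|R_m-R_{m'}\|_{C^1}\le\nu/2 .$$
Choose $c_0=r_*\iota^2/(2A_1)$. None of these choices depends on $T$.

Now fix $T$. Existence follows from Theorem 3. Part 3 follows from (4.1), since $\operatorname{tr}\chi$ decreases along the generators of $H$. Again by (4.1), there is $r_2\ge1$ such that $\operatorname{tr}\chi>0$ on $v=T$ wherever $|u|\ge r_2$. Put $r_1=5r_2C_1/c_1$.

Suppose that part 1 or part 2 fails along a sequence with $\delta_j\to0$. After passing to a subsequence, $r_{0,j}\to r_0\in[1,\infty]$, and
$$m_j\to m,\qquad\mathfrak m_j(r_*,\cdot)\to m_*\qquad\text{weak-}*.$$
By (4.2) and (4.3), we have $m_*\le m$ and $\langle m-m_*\rangle\le\iota$. Therefore $m_*\in\mathcal M$, and
$$R_{m_*}\le R_m,\qquad\|R_{m_*}-R_m\|_{C^1}\le\nu/2,\qquad R_{m_j}\to R_m\ \text{ in }C^1.$$

Let $R$ be continuous with $r_*<R<r_0$. Every weak-$*$ limit point $h$ of $\mathfrak m_j(R(\cdot),\cdot)$ satisfies
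$$m_*\le h\le m.\tag{6.1}$$
For constant $R$ this is (4.2). In general, approximate $R$ uniformly by step functions and use the bound on $\partial_R\mathfrak m_j$.

**Part 1.** Let $\lambda=\lim\lambda_j=\min(1,r_0/\max R_m)$, so that $\lambda\ge1/C_1$. Apply Lemma 6 to $m_*$, with a factor slightly smaller than $\lambda$. We obtain $R$ and $c>0$ with
$$r_*<R<r_0,\qquad\|R-\lambda R_m\|_{C^1}<\nu,\qquad Q[R]\le m_*-c.$$
Along a subsequence, Lemma 7 applies to $R$, and (6.1) gives $d_j\le-c$. By Lemma 5, $\Theta[R_j]<0$ for large $j$. So $\Sigma_{R_j}$ is trapped, and $\|R_j-\lambda_jR_{m_j}\|_{C^1}<\nu$. Thus part 1 cannot fail along the sequence.

**Part 2.** Since $r_{0,j}\ge r_1\ge C_1$, we have $\lambda_j=1$. Suppose there are $R^j$ with $\Theta[R^j]\le0$ and $\max(R^j-R_{m_j})>\nu$. At a maximum of $R^j$, (5.1) gives $\operatorname{tr}\chi\le0$. Hence $R^j\le r_2$.

By Lemma 6, choose $\tilde R$ and $c>0$ with
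$$Q[\tilde R]\ge m+c,\qquad|\tilde R-R_m|\le\tfrac12\min(\nu,c_1).$$
For large $j$, the numbers $\max(R^j/\tilde R)$ lie in $[1,2r_2/c_1]$. Along a subsequence they converge to some $t\ge1$. Then $r_*<t\tilde R<r_1$ and $Q[t\tilde R]\ge m+c$.

Apply Lemma 7 to $t\tilde R$. By (6.1), we obtain $R_j\to t\tilde R$ with $d_j\ge c$. The numbers $t_j=\max(R^j/R_j)$ tend to $1$. The homogeneity of $Q$, the bound on $\partial_R\mathfrak m_j$ and Lemma 5 then give $\Theta[t_jR_j]>0$ for large $j$.

But $R^j\le t_jR_j$, with equality at some point. At that point $\Theta[R^j]\ge\Theta[t_jR_j]>0$, a contradiction. $\square$
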